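\documentclass[oneside,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand\Hom{\operatorname{Hom}}
\newcommand\colim{\operatorname{colim}}
\newcommand\hocolim{\operatorname{hocolim}}
\newcommand\id{\operatorname{id}}
\newcommand\ran{\operatorname{ran}}
\newcommand\loc{\operatorname{loc}}
\newcommand\semiloc{\operatorname{sloc}}
\newcommand\Ex{\operatorname{Ex}}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cG{\mathcal{G}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
\newcommand\fA{\mathfrak{A}}
\newcommand\DD{\mathbb{D}}
\newcommand\Z{\mathbb{Z}}

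\numberwithin{equation}{section}

\begin{document}
\title[Localizing subcategories without combinatorial models]{Localizing subcategories
of stable homotopy categories without combinatorial models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Casacuberta, Guti\'errez and Rosick\'y deduced from Vop\v{e}nka's principle that,
in triangulated categories with combinatorial models, localizing subcategories are
singly generated and coreflective, and colocalizing subcategories are reflective.
We reach the same conclusions, with no model, for well-generated triangulated
categories that have ultraproducts or have length two. The first class contains
the categories with combinatorial models and the second contains all Brown categories.
For cohomological Bousfield classes, single generation and coreflectivity hold in every
well-generated category, given strongly compact cardinals. We also show in ZFC that
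the question of Hovey, Palmieri and Strickland behind these results has a negative
answer in general: there is a stable homotopy category, generated by its unit, with a
singly generated localizing ideal that is not the kernel of any localization.
\end{abstract}

\maketitle

\begin{center}
{\sc Introduction}
\end{center}

This article is concerned with the question, which goes back to \cite[p.~35]{HPS},
of whether localizing subcategories of stable homotopy categories are always coreflective.
Casacuberta, Guti\'errez and Rosick\'y \cite{CGR} answered it affirmatively under two
hypotheses: that Vop\v{e}nka's principle holds, and that the given triangulated
category $\cT$ has a combinatorial model. They proved that localizing subcategories of
$\cT$ are then singly generated and coreflective, that colocalizing subcategories are
reflective, and that the two kinds correspond bijectively under orthogonality.
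Our aim is to find out how far the hypothesis on models can be removed.
No model is assumed in \cite{HPS}, nor in Neeman's related questions about
well-generated categories \cite[Problems 7.2 and~7.3]{N2}.

The set-theoretical hypothesis has received more attention than the other one.
Weaker axioms suffice for classes of bounded logical complexity \cite{BCMR}, and the weak
Vop\v{e}nka principle suffices for the reflectivity of colocalizing subcategories \cite{CG};
see \cite{LM} for $\infty$\nobreakdash-categories. In all these works an elementary
embedding is applied to a model, where it becomes a morphism. An abstract triangulated
category offers no such passage from embeddings to morphisms. What is known without
models concerns subcategories generated by a \emph{set}, which are coreflective in every
well-generated category \cite{Kr},~\cite{N3}.

We first prove that all the conclusions above hold, under Vop\v{e}nka's principle,
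if $\cT$ is well generated and satisfies one of two conditions that refer only to its
triangulated structure (Theorem~\ref{main}). As in \cite{CGR}, semilocalizing and
semicolocalizing subcategories are included. The first condition is that $\cT$
\emph{has ultraproducts}, meaning that ultraproducts of homotopy groups are realized by
exact functors. It holds whenever there is a combinatorial model. The proof rests on a
version of \L o\'s's theorem for triangulated categories. The second condition is that
$\cT$ \emph{has length two}, meaning that each object is a retract of the cofibre of a
morphism between coproducts of objects from a fixed set. It holds in all Brown categories,
and in all compactly generated categories whose compact objects form an essentially
countable category. It also holds in categories that are known to have no model.

Next we consider cohomological Bousfield classes. We show that they are singly generated
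and coreflective in \emph{every} well-generated triangulated category, provided that
there are arbitrarily large strongly compact cardinals (Theorem~\ref{cohomological}).
The earlier existence theorems for cohomological localizations in \cite{BCMR}, \cite{CG}
and \cite{CGR} depend on models.

Finally, we prove that some hypothesis on $\cT$ is unavoidable. We construct in ZFC a
stable homotopy category in the sense of \cite{HPS}, generated by its unit, in which a
singly generated localizing ideal fails to be coreflective (Theorem~\ref{counterexample}).
Homological and cohomological localizations also fail to exist in it. Thus the general
question has a negative answer, whatever large cardinals exist. Localizing subcategories
that are not coreflective were found before in \cite{CN}, and related failures in \cite{MS}.
Those examples concern categories without Brown representability, which is one of the
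axioms of~\cite{HPS}.

We do not settle Neeman's problems for arbitrary well-generated categories.
Our counterexample is not well generated, and we do not know whether all well-generated
categories have ultraproducts.

\section{Well-generated categories and the Vop\v{e}nka property}
\label{WG}

\subsection{Terminology}

Categories have small hom-sets. Arguments with proper classes take place in
G\"odel--Bernays set theory with global choice. Adding Vop\v{e}nka's principle to this
theory gives a conservative extension of ZFC with the corresponding axiom scheme~\cite{Ha}.

Let $\cT$ be a triangulated category with products and coproducts. Following \cite{CGR},
a full subcategory is \emph{semilocalizing} if it is closed under coproducts, cofibres
and extensions, and \emph{localizing} if it is also closed under fibres. The dual notions
are \emph{semicolocalizing} and \emph{colocalizing}. We write $\semiloc(\cD)$ and
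$\loc(\cD)$ for the semilocalizing and the localizing subcategory generated by a
class~$\cD$. A subcategory generated by a set is generated by the coproduct of that set,
and is called \emph{singly generated}. We put
\begin{align*}
{}^{\perp}\cD&=\{X\mid \cT(\Sigma^kX,D)=0 \text{ for all $D\in\cD$ and $k\in\Z$}\},\\
\cD^{\perp}&=\{Y\mid \cT(\Sigma^kD,Y)=0 \text{ for all $D\in\cD$ and $k\in\Z$}\}.
\end{align*}
The \emph{semiorthogonal} classes ${}^{\dashv}\cD$ and $\cD^{\vdash}$ are defined by
the same formulas with $k\ge 0$.

A full subcategory $\cL$ is \emph{weakly reflective} if each object $A$ has a morphism to
an object of $\cL$ through which all such morphisms factor. We use two results from
\cite{CGR} that involve neither models nor large cardinals.
\begin{itemize}
\item[(R1)] A weakly reflective subcategory closed under retracts and fibres is
reflective \cite[Corollary~2.3]{CGR}.
\item[(R2)] The assignments $\cC\mapsto\cC^{\vdash}$ and $\cL\mapsto{}^{\dashv}\cL$ are
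inverse bijections between coreflective semilocalizing and reflective semicolocalizing
subcategories, matching the localizing ones with the colocalizing ones. The cofibre of the
coreflection of an object onto $\cC$ lies in $\cC^{\vdash}$ \cite[Theorem~1.4]{CGR}.
\end{itemize}

\subsection{Well-generated categories}

Let $\cT$ be well generated. We call an uncountable regular cardinal $\alpha$
\emph{admissible} if $\cT$ is $\alpha$\nobreakdash-compactly generated. All sufficiently
large regular cardinals are admissible. Let $\cT^{\alpha}$ be the subcategory of
$\alpha$\nobreakdash-compact objects. Let $\Ex_{\alpha}$ be the category of contravariant
additive functors from $\cT^{\alpha}$ to abelian groups that send coproducts of fewer than
$\alpha$ objects to products, and let
\[
H_{\alpha}\colon\cT\longrightarrow\Ex_{\alpha},\qquad H_{\alpha}X=\cT(-,X)|_{\cT^{\alpha}}.
\]
The following hold for admissible~$\alpha$. For the first three, see
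\cite[Chapters 4, 6 and~8]{N1} or \cite[\S\S\,5,~6]{Kr}. The fourth is the main theorem
of~\cite{N3}.
\begin{itemize}
\item[(W1)] $\cT^{\alpha}$ is essentially small, and any morphism from one of its objects
to a coproduct factors through fewer than $\alpha$ summands. For regular $\kappa\ge\alpha$,
the category $\cT^{\kappa}$ is the smallest triangulated subcategory that contains
$\cT^{\alpha}$ and is closed under coproducts of fewer than $\kappa$ objects.
Each object lies in some~$\cT^{\kappa}$.
\item[(W2)] $\Ex_{\alpha}$ is a cocomplete abelian category whose kernels, cokernels and
$\alpha$\nobreakdash-directed colimits are computed objectwise. The functor $H_{\alpha}$
is homological, preserves coproducts and reflects isomorphisms.
\item[(W3)] $\cT$ has products. Every object $X$ has a \emph{presentation}, consisting of
a sequence $0=X(0)\to X(1)\to\cdots$ whose cofibres are coproducts of
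$\alpha$\nobreakdash-compact objects, and a triangle
$\coprod_nX(n)\to\coprod_nX(n)\to X\to\Sigma\coprod_nX(n)$.
\item[(W4)] If $\cD$ is a set, then $\semiloc(\cD)$ is coreflective.
\end{itemize}

\subsection{The Vop\v{e}nka property}

Reflections and coreflections are obtained by different methods in \cite{CGR}.
In fact both follow from a single property.

\begin{defi}
A category has the \emph{Vop\v{e}nka property} if, for each family of morphisms
$f_{\beta}\colon A\to X_{\beta}$ with a common domain, indexed by all the ordinals,
there exist $\beta<\gamma$ and $\varphi\colon X_{\beta}\to X_{\gamma}$ with
$\varphi\circ f_{\beta}=f_{\gamma}$.
\end{defi}

\begin{theo}
\label{formal}
Let $\cT$ be a well-generated triangulated category with the Vop\v{e}nka property.
\begin{itemize}
\item[{\rm (i)}] Every semilocalizing subcategory, and every localizing subcategory,
is singly generated and coreflective.
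\item[{\rm (ii)}] Every full subcategory closed under products and fibres is reflective.
\item[{\rm (iii)}] Semiorthogonality is a bijection between semilocalizing and
semicolocalizing subcategories, and orthogonality is a bijection between localizing
and colocalizing subcategories.
\end{itemize}
\end{theo}

\begin{proof}
Suppose that a semilocalizing subcategory $\cC$ is not generated by a set. Given a set
$\cD\subseteq\cC$, choose $Z\in\cC$ outside $\semiloc(\cD)$. By (W4) and (R2), the cofibre
of the coreflection of $Z$ onto $\semiloc(\cD)$ is a nonzero object of
$\cC\cap\cD^{\vdash}$. Hence we may choose recursively nonzero objects $X_{\gamma}\in\cC$,
for all ordinals~$\gamma$, with $\cT(X_{\beta},X_{\gamma})=0$ whenever $\beta<\gamma$.
Let $A$ be the coproduct of the objects in a skeleton of $\cT^{\alpha}$, with $\alpha$
admissible. There are nonzero morphisms $f_{\gamma}\colon A\to X_{\gamma}$, and they
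contradict the Vop\v{e}nka property. Thus $\cC=\semiloc(D)$ for some object~$D$, and $\cC$
is coreflective by~(W4). If $\cC$ is localizing, then also $\cC=\loc(D)$. This proves~(i).

For (ii) we argue as in \cite[Theorem~2.1]{CGR}. Let $\cL$ be closed under products and
fibres. If an object $A$ had no weak reflection onto~$\cL$, we could choose recursively
$f_{\gamma}\colon A\to X_{\gamma}$, with $X_{\gamma}\in\cL$, not factoring through
\begin{equation}
\label{partial}
(f_{\beta})_{\beta<\gamma}\colon A\longrightarrow\textstyle\prod_{\beta<\gamma}X_{\beta}.
\end{equation}
This again contradicts the Vop\v{e}nka property, so $\cL$ is weakly reflective.
Any retract of an object $X$ is the fibre of an endomorphism of a countable product of
copies of~$X$, so (R1) applies. Part (iii) follows from (i), (ii) and~(R2).
\end{proof}

\section{Triangulated categories with ultraproducts}
\label{UP}

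\subsection{Ultraproducts}

For an ultrafilter $U$ on a set~$I$, we denote by $\prod_UG_i$ the ultraproduct of
abelian groups $G_i$. The words ``almost all'' refer to~$U$.

\begin{defi}
\label{ultra}
A well-generated triangulated category $\cT$ \emph{has ultraproducts} if there is an
admissible $\alpha$ with the following property. For each $\alpha$\nobreakdash-complete
ultrafilter $U$ on a set~$I$, there are an exact functor $R\colon\cT^I\to\cT$ and a
natural transformation $q\colon\prod_iY_i\to RY$ that induces an isomorphism
\begin{equation}
\label{axiom}
\textstyle\prod_U\cT(t,Y_i)\cong\cT(t,RY)
\end{equation}
for every $t\in\cT^{\alpha}$ and every family $Y=(Y_i)_{i\in I}$.
\end{defi}

If $Y_i=0$ for almost all~$i$, then $RY=0$. Hence $R$ can be applied to families of
objects and morphisms that are only defined for almost all~$i$, and it identifies families
of morphisms that agree for almost all~$i$. For the same reason, $q$ induces a natural map
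$\prod_U\cT(t,Y_i)\to\cT(t,RY)$ for every object~$t$.

\begin{lemma}
\label{extend}
If $U$ is $\kappa$\nobreakdash-complete for a regular $\kappa\ge\alpha$, then
\eqref{axiom} holds for all $t\in\cT^{\kappa}$.
\end{lemma}

\begin{proof}
Both sides are cohomological in $t$ and send coproducts of fewer than $\kappa$ objects
to products. Apply~(W1).
\end{proof}

Definition~\ref{ultra} covers the situation of \cite{CGR}, since a stable combinatorial
model category yields a strong stable derivator~\cite{Gr}. Our derivators are defined on
all small categories and send arbitrary disjoint unions to products.

\begin{propo}
\label{derivator}
A well-generated triangulated category that underlies a strong stable derivator
has ultraproducts.
\end{propo}

\begin{proof}
Let $\DD$ be the derivator. Its values are triangulated, and its restriction and Kan
extension functors are exact~\cite{Gr}. Let $\alpha$ be admissible and let $P$ be an
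$\alpha$\nobreakdash-directed poset. We claim that
\begin{equation}
\label{directed}
\colim_{p\in P}H_{\alpha}F_p\longrightarrow H_{\alpha}\hocolim_PF
\end{equation}
is an isomorphism for all $F\in\DD(P)$. By (W2), both sides are homological in $F$ and
preserve coproducts. The evaluation functors $F\mapsto F_p$ preserve coproducts, jointly
reflect isomorphisms, and have left adjoints~$p_!$. Hence the objects $p_!t$ with $p\in P$
and $t\in\cT^{\alpha}$ form a set of perfect generators, so they generate $\DD(P)$ as a
localizing subcategory \cite[\S\,5.1]{Kr}. For $F=p_!t$, the map \eqref{directed} is the
identity of $H_{\alpha}t$. The claim follows.

Now let $U$ be an $\alpha$\nobreakdash-complete ultrafilter on~$I$. Order the nonempty
subsets of $I$ by reverse inclusion, and embed $I$ in this poset as the singletons.
The right Kan extension of $Y\in\cT^I\simeq\DD(I)$ has value $\prod_{i\in J}Y_i$ at~$J$.
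Let $RY$ be the homotopy colimit of its restriction to the $\alpha$\nobreakdash-directed
subposet~$U$, and let $q$ be the canonical morphism from the value at $J=I$.
Then \eqref{axiom} is an instance of~\eqref{directed}.
\end{proof}

\subsection{Ultrafilters on sets of elementary embeddings}

The next lemma is a form of Magidor's description of large cardinals by means of
embeddings with small domain~\cite{Ma}.

\begin{lemma}
\label{embeddings}
Assume Vop\v{e}nka's principle and let $\fA$ be a class. Every closed unbounded class of
ordinals contains an inaccessible cardinal $\kappa$ with the following property. For each
limit ordinal $\theta>\kappa$, the set $I$ of elementary embeddings
\[
e\colon(V_{\eta},\in,\fA\cap V_{\eta})\longrightarrow(V_{\theta},\in,\fA\cap V_{\theta}),
\qquad \eta<\kappa,
\]
carries a $\kappa$\nobreakdash-complete ultrafilter $U$ such that:
\begin{itemize}
\item[{\rm (a)}] Each $x\in V_{\theta}$ lies in $\ran e$ for almost all~$e$.
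If $x\in V_{\kappa}$, then $e(x)=x$ for almost all~$e$.
\item[{\rm (b)}] If $y_e\in\ran e$ for almost all~$e$, then there is an $x$ such that
$y_e=x$ for almost all~$e$.
\end{itemize}
\end{lemma}

\begin{proof}
By \cite[Theorem~6]{Ha}, the given closed unbounded class contains an
$\fA$\nobreakdash-extendible cardinal~$\kappa$. Thus, for each $\theta>\kappa$, there is
an elementary embedding
\[
j\colon(V_{\theta+\omega},\in,\fA\cap V_{\theta+\omega})\longrightarrow
(V_{\theta'},\in,\fA\cap V_{\theta'})
\]
with critical point $\kappa$ and $j(\kappa)>\theta$. Its restriction $j_0$ to $V_{\theta}$
belongs to $j(I)$, so $U=\{J\subseteq I\mid j_0\in j(J)\}$ is a
$\kappa$\nobreakdash-complete ultrafilter. Part (a) holds since $j(x)=j_0(x)$, and $j(x)=x$
for $x\in V_{\kappa}$. In~(b), the value of $j(y)$ at $j_0$ lies in $\ran j_0$. It is
therefore $j(x)$ for some $x\in V_{\theta}$, which means that $y_e=x$ for almost all~$e$.
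\end{proof}

\subsection{A \L o\'s theorem}

An embedding $e$ need not induce a morphism from $e^{-1}(X)$ to an object~$X$.
We will instead map $e^{-1}(X)$ to the ultraproduct of all these preimages,
and then use that small objects cannot distinguish this ultraproduct from~$X$.

\begin{theo}
\label{los}
Under Vop\v{e}nka's principle, every well-generated triangulated category with
ultraproducts has the Vop\v{e}nka property.
\end{theo}

\begin{proof}
Let morphisms $f_{\beta}\colon A\to X_{\beta}$ be given for all ordinals~$\beta$.
Fix $\alpha$ as in Definition~\ref{ultra} and a skeleton $\cS$ of~$\cT^{\alpha}$.
Write $\cT_{\theta}$ for the full subcategory of the objects that lie in~$V_{\theta}$.
Call a limit ordinal $\theta$ \emph{closed} if, for all $Z,Z'\in\cT_{\theta}$, the set
$\cT(Z,Z')$ and the objects $\Sigma^kZ$ with $k\in\Z$ lie in~$V_{\theta}$, and
$Z\in\cT^{\lambda}$ for some admissible $\lambda<\theta$. These ordinals form a closed
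unbounded class.

Let $\fA$ be a class that codes the triples $(Z,Z',\cT(Z,Z'))$, the composition, addition
and suspension of~$\cT$, its triangles, its coproduct cocones, and the triples
$(\beta,X_{\beta},f_{\beta})$. Choose a closed $\kappa$ as in Lemma~\ref{embeddings} with
$A,\cS\in V_{\kappa}$ and $\kappa>\alpha$. Note that $\cT_{\kappa}\subseteq\cT^{\kappa}$.
Put $X=X_{\kappa}$ and $f=f_{\kappa}$, and fix a presentation of $X$ as in~(W3).
Choose a closed $\theta>\kappa$ such that $V_{\theta}$ contains this presentation,
cocones exhibiting all suspensions of its cofibres as coproducts of objects of~$\cS$,
and cocones exhibiting each $\Sigma^k\coprod_nX(n)$ as the coproduct of the $\Sigma^kX(n)$.
Take $I$ and $U$ from Lemma~\ref{embeddings}, and $R$ and $q$ from Definition~\ref{ultra}.

For $x\in V_{\theta}$, the preimage $x^e=e^{-1}(x)$ is defined for almost all~$e$.
If $x$ is an object, a morphism, a triangle or a coproduct cocone, then so is $x^e$ for
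almost all~$e$, by our choice of~$\fA$. Hence
\[
W\colon\cT_{\theta}\longrightarrow\cT,\qquad WZ=R\big((Z^e)_e\big),
\]
is an additive functor that takes triangles to triangles.

\smallskip
\emph{Step 1. For $t\in\cT_{\kappa}$ and $Z\in\cT_{\theta}$, the map}
\[
\omega\colon\cT(t,Z)\longrightarrow\cT(t,WZ),\qquad \omega(u)=q\circ(u^e)_e,
\]
\emph{is an isomorphism, natural in $t$ and~$Z$.}
Each object or morphism of $\cT_{\kappa}$ is fixed by almost all~$e$, so $\omega$ is
defined and natural. By Lemma~\ref{extend}, it suffices to see that $u\mapsto(u^e)_e$ is a
bijection from $\cT(t,Z)$ to $\prod_U\cT(t,Z^e)$. It is clearly injective. Suppose given
morphisms $v_e\colon t\to Z^e$. For almost all $e$ we have $\cT(t,Z^e)=\cT(t,Z)^e$, so
$e(v_e)$ is defined and lies in $\cT(t,Z)$. By Lemma~\ref{embeddings}(b), it has a constant
value $u$ for almost all~$e$, and then $v_e=u^e$.

\smallskip
\emph{Step 2. The functor $W$ preserves coproduct cocones that lie in~$V_{\theta}$.}
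By Step~1, $H_{\alpha}W$ is naturally isomorphic to $H_{\alpha}$ on~$\cT_{\theta}$.
The claim follows since $H_{\alpha}$ preserves coproducts and reflects isomorphisms.

\smallskip
\emph{Step 3. For every family $Y=(Y_e)_e$, the map}
\[
\rho_Z\colon\textstyle\prod_U\cT(Z^e,Y_e)\longrightarrow\cT(WZ,RY)
\]
\emph{given by the functor $R$ is bijective for $Z=X$.}
The map $\rho_Z$ is natural in $Z\in\cT_{\theta}$, and both sides send triangles to exact
sequences.

Suppose first that $Z=t\in\cS$. The morphism $\omega(\id_t)\colon t\to Wt$ is invertible,
since it induces $\omega$ on~$H_{\alpha}$. By naturality of~$q$, composing $\rho_t$ with
restriction along $\omega(\id_t)$ gives the isomorphism \eqref{axiom}. Hence $\rho_t$ is
bijective.

Suppose next that $Z=\coprod_{s\in S}Z_s$ with cocone in~$V_{\theta}$, and that every
$\rho_{Z_s}$ is bijective. For almost all~$e$, the object $Z^e$ is the coproduct of the
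$Z_s^e$ with $s\in S\cap\ran e$. Consider the restriction map
\[
\textstyle\prod_U\prod_{s\in S\cap\ran e}\cT(Z_s^e,Y_e)\longrightarrow
\prod_{s\in S}\prod_U\cT(Z_s^e,Y_e).
\]
It is surjective, as one sees by choosing a representative for each~$s$. If a family
$(g_e)_e$ is nonzero for almost all~$e$, pick $s_e\in S\cap\ran e$ at which $g_e$ has a
nonzero component. By Lemma~\ref{embeddings}(b), $s_e$ is constant for almost all~$e$,
so the image of $(g_e)_e$ is nonzero. Thus the restriction map is bijective, and Step~2
shows that $\rho_Z$ is bijective.

The five-lemma and induction on $n$ now show that $\rho$ is bijective on all the objects
$\Sigma^kX(n)$. It is therefore bijective on all $\Sigma^k\coprod_nX(n)$, and hence on~$X$.

\smallskip
\emph{Step 4. Conclusion.}
Let $Y$ be the constant family at $WX$, and let $\Delta\colon WX\to\prod_eWX$ be the
diagonal. By Step~3, there is a family $\varphi$ of morphisms $\varphi_e\colon X^e\to WX$
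with $R\varphi=q\circ\Delta$. Then
\[
q\circ(\varphi_e\circ f^e)_e=R\varphi\circ\omega(f)=q\circ\Delta\circ\omega(f).
\]
Since $A\in\cT^{\kappa}$, Lemma~\ref{extend} gives $\varphi_e\circ f^e=\omega(f)$ for
almost all~$e$. Fix such an $e$ with $\kappa\in\ran e$, and let
$\beta=e^{-1}(\kappa)<\kappa$. Then $X^e=X_{\beta}$ and $f^e=f_{\beta}$, and both lie
in~$V_{\kappa}$. By Step~1, $\varphi_e=\omega(\psi)$ for some $\psi\colon X_{\beta}\to X$,
and
\[
\omega(\psi\circ f_{\beta})=\varphi_e\circ f_{\beta}=\omega(f).
\]
Therefore $\psi\circ f_{\beta}=f_{\kappa}$, as required.
\end{proof}

\section{Triangulated categories of length two}
\label{LT}

We say that $\cT$ \emph{has length two} if there is a set $\cG$ such that every object is
a retract of the cofibre of a morphism between coproducts of objects of~$\cG$.
This property passes to the image of any exact localization.

Suppose that $\cT$ is compactly generated and that the restriction of each $\cT(-,X)$ to
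the compact objects has projective dimension at most one. Realizing a free resolution of
length one shows that $\cT$ has length two. This applies if the category of compact
objects is essentially countable \cite{N0}, and it applies to all Brown categories in the
sense of \cite[\S\,4.1]{HPS}; see \cite{N0} and \cite[\S\,11]{Be}. The category of all
free $\Z/4$\nobreakdash-modules, with the triangulation of \cite{MSS} and \cite{HL},
is compactly generated and has length two. By \cite{MSS}, it has no model.

\begin{lemma}
\label{lifting}
Let $\cT$ be well generated of length two, and let $A$ be an object. Let $\alpha$ be
admissible with $\cG\cup\{A\}\subseteq\cT^{\alpha}$. Suppose given $f\colon A\to X$,
$f'\colon A\to X'$ and $\tau\colon H_{\alpha}X\to H_{\alpha}X'$ with $\tau(f)=f'$.
Then $f'$ factors through~$f$.
\end{lemma}

\begin{proof}
If $i\colon X\to\widetilde X$ has a retraction~$r$, we may replace $f$ by $i\circ f$ and
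$\tau$ by $\tau\circ H_{\alpha}r$. So we may assume that there is a triangle
$P_1\to P_0\to X\to\Sigma P_1$, where $P_0$ and $P_1$ are coproducts of objects of~$\cG$.
Let $p\colon P_0\amalg A\to X$ be given by $P_0\to X$ and~$f$, and let $F$ be its fibre.
The octahedral axiom yields a triangle
\[
P_1\longrightarrow F\longrightarrow A\longrightarrow\Sigma P_1.
\]
Its last arrow factors through fewer than $\alpha$ summands. Hence $F$ is the direct sum
of an $\alpha$\nobreakdash-compact object and the remaining summands of~$P_1$.

If $Q$ is a coproduct of $\alpha$\nobreakdash-compact objects, then
$\cT(Q,X')\cong\Hom(H_{\alpha}Q,H_{\alpha}X')$, by the Yoneda lemma and~(W2).
Taking $Q=P_0\amalg A$, we find that $\tau\circ H_{\alpha}p$ is induced by a morphism
$p'\colon P_0\amalg A\to X'$. Taking $Q=F$, we find that $p'$ vanishes on~$F$.
Thus $p'=\varphi\circ p$ for some $\varphi\colon X\to X'$, and restriction to $A$ gives
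$f'=\varphi\circ f$.
\end{proof}

We can now state our extension of the main theorem of~\cite{CGR}.

\begin{theo}
\label{main}
Let $\cT$ be a well-generated triangulated category that has ultraproducts or has length
two. If Vop\v{e}nka's principle holds, then every semilocalizing subcategory of $\cT$ is
singly generated and coreflective, and every full subcategory closed under products and
fibres is reflective. Moreover, semilocalizing subcategories correspond bijectively to
semicolocalizing ones, and localizing subcategories to colocalizing ones.
\end{theo}

\begin{proof}
By Theorems \ref{formal} and~\ref{los}, it remains to prove the Vop\v{e}nka property when
$\cT$ has length two. Given $f_{\beta}\colon A\to X_{\beta}$ for all ordinals~$\beta$,
choose $\alpha$ as in Lemma~\ref{lifting}. The category of additive presheaves on
$\cT^{\alpha}$ under $H_{\alpha}A$ is locally presentable. By \cite[6.3]{AR}, there are
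$\beta<\gamma$ and a natural transformation $H_{\alpha}X_{\beta}\to H_{\alpha}X_{\gamma}$
that sends $f_{\beta}$ to~$f_{\gamma}$. Now apply Lemma~\ref{lifting}.
\end{proof}

For categories of length two, the reflectivity statement needs only the weak Vop\v{e}nka
principle, as it does for categories with models \cite{CG}. Indeed, the objects
\eqref{partial} under $A$ admit morphisms from later terms to earlier ones and none in the
other direction. By Lemma~\ref{lifting}, the same is true after applying~$H_{\alpha}$.
Such sequences are excluded by the semi-weak Vop\v{e}nka principle, which is equivalent to
the weak one by a theorem of Wilson; see \cite[\S\,1.1]{CG}.

\section{Cohomological Bousfield classes}
\label{CB}

In this section $\cT$ is an arbitrary well-generated triangulated category. Recall that an
uncountable regular cardinal $\kappa$ is \emph{strongly compact} if every
$\kappa$\nobreakdash-complete filter extends to a $\kappa$\nobreakdash-complete
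ultrafilter. Such cardinals are inaccessible, and Vop\v{e}nka's principle provides
arbitrarily large ones. The following is an infinitary analogue of the fact that finite
modules are pure-injective.

\begin{lemma}
\label{injective}
Let $\alpha$ be admissible and $\kappa>\alpha$ strongly compact. Suppose that
$|\cT(t,Y)|<\kappa$ for all $t\in\cT^{\alpha}$. Then the same bound holds for all
$t\in\cT^{\kappa}$, the functor $H_{\kappa}Y$ is injective in $\Ex_{\kappa}$, and
\[
\cT(X,Y)\longrightarrow\Hom(H_{\kappa}X,H_{\kappa}Y)
\]
is bijective for all~$X$.
\end{lemma}

\begin{proof}
The bound follows from (W1), since $\kappa$ is inaccessible. Replace $\cT^{\kappa}$ by a
skeleton. Let $M\subseteq M'$ in $\Ex_{\kappa}$, and let $f\colon M\to H_{\kappa}Y$ be a
morphism. Introduce an unknown $y(x)\in\cT(t,Y)$ for each $t\in\cT^{\kappa}$ and
$x\in M'(t)$. Whenever finitely many elements $x_a\in M'(t_a)$ and morphisms
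$u_a\colon s\to t_a$ in $\cT^{\kappa}$ satisfy $\sum_ax_au_a\in M(s)$, impose the equation
\[
\textstyle\sum_ay(x_a)\circ u_a=f\big(\sum_ax_au_a\big).
\]
A solution of this system is an extension of $f$ to~$M'$.

Consider a subsystem of fewer than $\kappa$ equations. By taking coproducts over its
unknowns and over its equations, we may rewrite it as one equation $y\circ u=f(xu)$.
Here $u\colon s\to t$ lies in $\cT^{\kappa}$, the element $x\in M'(t)$ satisfies
$xu\in M(s)$, and $y\in\cT(t,Y)$ is unknown. If $v\colon r\to s$ is the fibre of~$u$, then
$f(xu)\circ v=f(xuv)=0$. Hence the subsystem has a solution.

Choose a solution for each such subsystem. By strong compactness, there is a
$\kappa$\nobreakdash-complete ultrafilter on the set of these subsystems such that each
equation belongs to almost all of them. Each unknown has fewer than $\kappa$ possible
values, so it takes one value in almost all the chosen solutions. These values solve the
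whole system. Thus $H_{\kappa}Y$ is injective.

It follows from this and (W2) that $\Hom(H_{\kappa}(-),H_{\kappa}Y)$ is cohomological and
sends coproducts to products. The natural map to it from $\cT(-,Y)$ is bijective on
$\cT^{\kappa}$ by the Yoneda lemma, hence on $\loc(\cT^{\kappa})=\cT$.
\end{proof}

\begin{theo}
\label{cohomological}
Suppose that there are arbitrarily large strongly compact cardinals. If $\cD$ is a set of
objects in a well-generated triangulated category, then ${}^{\dashv}\cD$ and
${}^{\perp}\cD$ are singly generated and coreflective.
\end{theo}

\begin{proof}
It suffices to treat $\cC={}^{\dashv}\cD$, since the other case is obtained by closing
$\cD$ under suspension. Let $Y$ be the product of the objects $\Sigma^{-k}D$ with $D\in\cD$
and $k\ge0$. Then $\cC=\{X\mid\cT(X,Y)=0\}$, and $\Sigma^{-1}Y$ is a retract of~$Y$.
Choose $\kappa$ as in Lemma~\ref{injective}.

Let $x\colon t\to X$ be a morphism with $t\in\cT^{\kappa}$ and $X\in\cC$. Suppose that
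$y\colon t\to Y$ is such that $H_{\kappa}y$ vanishes on the kernel of $H_{\kappa}x$.
By Lemma~\ref{injective}, $y$ factors through~$x$, so $y=0$. Hence for each nonzero
$y\in\cT(t,Y)$ there is a morphism $u_y\colon s_y\to t$ in $\cT^{\kappa}$ with
$x\circ u_y=0$ and $y\circ u_y\ne0$. There are fewer than $\kappa$ such~$y$, so the
cofibre $t'$ of $\coprod_ys_y\to t$ lies in~$\cT^{\kappa}$. By construction, $x$ factors
through $t\to t'$, and the map $\cT(t',Y)\to\cT(t,Y)$ is zero.

By iteration we obtain a sequence $t=t_0\to t_1\to\cdots$ in $\cT^{\kappa}$, with
compatible morphisms to~$X$, whose arrows induce zero on $\cT(-,Y)$ and therefore on
$\cT(\Sigma-,Y)$. Its homotopy colimit $c$ lies in $\cT^{\kappa}$ and satisfies
$\cT(c,Y)=0$. Thus $x$ factors through an object of $\cC\cap\cT^{\kappa}$.

Let $\cC'=\semiloc(\cC\cap\cT^{\kappa})$, which is singly generated and is coreflective
by~(W4). Given $Z\in\cC$, the cofibre $X$ of its coreflection onto $\cC'$ lies in $\cC$ and
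receives no nonzero morphism from~$\cC'$. By the previous paragraph, $H_{\kappa}X=0$.
Hence $X=0$, and $\cC=\cC'$.
\end{proof}

\section{A localizing ideal that is not coreflective}
\label{CE}

According to \cite[Definition~1.1.4]{HPS}, a \emph{stable homotopy category} is a
triangulated category with coproducts and a compatible closed symmetric monoidal structure,
subject to two conditions. It must be generated, as a localizing subcategory, by a set of
strongly dualizable objects, and every cohomological functor sending coproducts to products
must be representable. If the unit alone generates, then all localizing subcategories are
ideals.

This section takes place in ZFC. The underlying idea is that a functor which increases
cardinalities has no fixed points, and hence no free algebras, by Lambek's lemma~\cite{La}.
We use such a functor $N$ with $N\circ N=0$. This vanishing is what gives Brown
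representability. It is lost after a suitable localization, and so that localization
cannot exist.

\subsection{A functor of square zero}

Let $k$ be the field with two elements, $\Omega$ the Cantor set, and $B$ the ring of
locally constant functions $\Omega\to k$. Tensor products are over~$B$, and every
$B$\nobreakdash-module is flat. For $x\in\Omega$, let $k_x$ be the residue field at~$x$.
For a module $M$ and a clopen set~$O$, write $M(O)=1_OM$ and
\[
M_x=k_x\otimes M=\colim_{O\ni x}M(O).
\]
Thus $M_x$ is a quotient of $M(O)$ if $x\in O$. We write $M^*$ for the
$B$\nobreakdash-module $\Hom_k(M,k)$.

Choose a countable dense subset $Q\subset\Omega$. Its complement $S$ is also dense. Put
\[
E=\bigoplus_{x\in S}k_x,\qquad E'=\bigoplus_{y\in Q}k_y,\qquad
NM=E\otimes(E'\otimes M)^{**}.
\]
The functor $N$ is exact and $B$\nobreakdash-linear, so $(NM)(O)=N(M(O))$. Since
$E\otimes E'=0$, we have $E'\otimes NM=0$ and $NNM=0$.

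\begin{lemma}
\label{growth}
If $\mu$ is an infinite cardinal and $|M_y|\ge\mu$ for all $y\in Q$, then
$|(NM)_x|\ge2^{\mu}$ for all $x\in S$.
\end{lemma}

\begin{proof}
Let $D=(E'\otimes M)^*=\prod_{y\in Q}M_y^*$. Each factor contains a copy of the vector
space~$k^{\mu}$. The resulting diagonal map $k^{\mu}\to D\to D_x$ is injective, since every
neighbourhood of $x$ meets~$Q$. Dualizing the surjection $D\to D_x$ and taking stalks
embeds $(D_x)^*$ into $(D^*)_x=(NM)_x$. Hence $|(NM)_x|\ge|D_x|\ge2^{\mu}$.
\end{proof}

\subsection{Construction of the category}

Let $\cA$ be the category of pairs $(M,\delta)$, where $M$ is a $B$\nobreakdash-module and
$\delta\colon M\to NM$ is $B$\nobreakdash-linear. A morphism $(M,\delta)\to(M',\delta')$ is
a linear map $g$ with $\delta'\circ g=Ng\circ\delta$. This category is abelian and has
coproducts. Its kernels, cokernels and coproducts are preserved by the forgetful functor
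$V(M,\delta)=M$. Put $\iota M=(M,0)$, and let $CM$ be $M\oplus NM$ with structure map
\[
M\oplus NM\longrightarrow N(M\oplus NM)=NM,\qquad (m,n)\longmapsto n.
\]
A morphism $(M,\delta)\to CM'$ is a pair $(g,Ng\circ\delta)$ with $g\colon M\to M'$
arbitrary. Hence $C$ is right adjoint to~$V$. The functors $V$, $\iota$ and $C$ are exact,
and $CNM=\iota NM$. For $X=(M,\delta)$ there is a natural exact sequence
\begin{equation}
\label{resolution}
0\longrightarrow X\longrightarrow CM\longrightarrow\iota NM\longrightarrow0,
\end{equation}
whose maps are $m\mapsto(m,\delta m)$ and $(m,n)\mapsto n+\delta m$.

We define $(M,\delta)\otimes(M',\delta')$ to be $M\otimes M'$ with the structure map
\[
m\otimes m'\longmapsto N(-\otimes m')(\delta m)+N(m\otimes-)(\delta'm').
\]
This expression is bilinear because $N$ is $B$\nobreakdash-linear. By functoriality of~$N$,
tensor products of morphisms are morphisms, and so are the associativity, symmetry and unit
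isomorphisms of $B$\nobreakdash-modules. Thus $\cA$ is symmetric monoidal with unit
$\iota B$. It is also closed. Indeed, for $X=(M,\delta)$ and $X'=(M',\delta')$, the
sequence \eqref{resolution} for $X'$ shows that $\cA(-\otimes X,X')$ is the kernel of a map
between the functors represented by $C\Hom_B(M,M')$ and $C\Hom_B(M,NM')$, and so it is
representable.

We use complexes of period one, that is, objects with an endomorphism $d$ such that
$d^2=0$. Let $\cK$ be the homotopy category of such complexes in~$\cA$. It is triangulated,
with the identity as suspension. Since $k$ has characteristic two, the usual formulas give
$\cK$ a compatible closed symmetric monoidal structure. The acyclic complexes form a
localizing subcategory~$\cN$, which is an ideal by the K\"unneth formula on stalks.
We define
\[
\cT=\cK/\cN.
\]

Let $\cD$ be the analogous derived category of $B$\nobreakdash-modules. It is the derived
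category of the graded ring $B[u^{\pm1}]$ with $u$ of degree one. Hence it is compactly
generated by $B$ and has homotopically injective resolutions. The functors $V$, $\iota$,
$C$ and $N$, and the adjunction between $V$ and~$C$, pass to derived categories.
Both $V$ and $\iota$ preserve coproducts.

For a complex $X=(M,\delta)$, the sequence \eqref{resolution} yields a triangle in~$\cT$.
By adjunction we obtain, for each $A\in\cD$, a periodic exact sequence
\begin{equation}
\label{les}
\cT(\iota A,X)\stackrel{V}{\longrightarrow}\cD(A,M)\stackrel{\delta_*}{\longrightarrow}
\cD(A,NM)\longrightarrow\cT(\iota A,X).
\end{equation}
Its last arrow is $g\mapsto\partial\circ\iota g$, where $\partial\colon\iota NM\to X$ is
the connecting morphism of the triangle.

\begin{propo}
\label{axioms}
The category $\cT$ is a stable homotopy category generated by its unit.
\end{propo}

\begin{proof}
We first show that each complex admits a quasi-isomorphism into an object of~$\cN^{\perp}$.
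If $M\to I$ is a homotopically injective resolution, then $CM\to CI$ is such a
quasi-isomorphism. The complexes that admit one are closed under fibres in~$\cK$.
By \eqref{resolution}, every complex $X=(M,\delta)$ maps by a quasi-isomorphism to the
fibre of a morphism $CM\to CNM$, which proves the claim.

Consequently $\cT$ is equivalent to $\cN^{\perp}$ and has small hom-sets. As $\cN$ is a
localizing ideal, coproducts and tensor products descend to~$\cT$. If $Y\in\cN^{\perp}$,
then the internal hom $F(X,Y)$ of $\cK$ lies in $\cN^{\perp}$, and it vanishes for
$X\in\cN$. So $\cT$ inherits from $\cK$ a closed symmetric monoidal structure compatible
with the triangulation.

Since $\cD=\loc(B)$, the subcategory $\loc(\iota B)$ contains every~$\iota M$.
By \eqref{resolution} applied to $\iota M$, it contains every~$CM$.
By \eqref{resolution} again, it is all of~$\cT$.

Finally, let $\Phi$ be a cohomological functor on $\cT$ that sends coproducts to products.
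Brown representability in $\cD$ gives an object $M$ and an element $\xi\in\Phi(\iota M)$
such that
\begin{equation}
\label{universal}
\cD(A,M)\longrightarrow\Phi(\iota A),\qquad g\longmapsto\Phi(\iota g)(\xi),
\end{equation}
is bijective for all~$A$. Let $\partial\colon\iota NM\to\iota M$ be the connecting morphism
for $X=\iota M$, and let $a\colon NM\to M$ correspond to $\Phi(\partial)(\xi)$ under
\eqref{universal}. Form a triangle
\[
\iota NM\xrightarrow{\;\partial+\iota a\;}\iota M\xrightarrow{\;p\;}Z\longrightarrow\iota NM.
\]
Since $\Phi(\partial+\iota a)(\xi)=0$, we have $\xi=\Phi(p)(\zeta)$ for some
$\zeta\in\Phi(Z)$.

The sequence \eqref{les} gives isomorphisms
\[
\cT(\iota A,\iota NM)\cong\cD(A,NM),\qquad
\cT(\iota A,\iota M)\cong\cD(A,M)\oplus\cD(A,NM),
\]
where $(g,h)$ corresponds to $\iota g+\partial\circ\iota h$. In these terms,
$\partial+\iota a$ induces the injective map $h\mapsto(a\circ h,h)$. It follows that
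$g\mapsto p\circ\iota g$ is a bijection $\cD(A,M)\to\cT(\iota A,Z)$. Its composite with the
map $\cT(\iota A,Z)\to\Phi(\iota A)$ defined by $\zeta$ is \eqref{universal}. Hence the
natural transformation $\cT(-,Z)\to\Phi$ is bijective on all objects~$\iota A$, and
therefore on $\loc(\iota B)=\cT$.
\end{proof}

\subsection{Failure of localization}

Let $\cJ=\{X\in\cT\mid\iota E\otimes X=0\}$ be the Bousfield class of~$\iota E$.
Writing $H$ for homology, a complex $(M,\delta)$ lies in $\cJ$ if and only if $(HM)_x=0$
for all $x\in S$. In particular $\iota E'\in\cJ$. Since
$\cT(X,C(E^*))\cong\cD(VX,E^*)\cong(E\otimes HVX)^*$, we also have
$\cJ={}^{\perp}C(E^*)$. So $\cJ$ is a cohomological Bousfield class as well.

\begin{theo}
\label{counterexample}
In the stable homotopy category~$\cT$, no localizing subcategory $\cC$ with
$\iota E'\in\cC\subseteq\cJ$ is coreflective. In particular, neither the singly generated
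localizing ideal $\loc(\iota E')$ nor the Bousfield class $\cJ$ is the kernel of an exact
localization, and the colocalizing subcategory $\cJ^{\perp}$ is not reflective.
\end{theo}

\begin{proof}
Suppose that $\cC$ is coreflective. By (R2), there is a morphism $\iota B\to Y$ with fibre
in $\cC$ and with $Y\in\cC^{\perp}$. Write $Y=(M,\delta)$. As $\cC\subseteq\cJ$,
\begin{equation}
\label{stalks}
(HM)_x\cong k\qquad\text{for all }x\in S.
\end{equation}
Let $F\in\cD$ be the fibre of $\delta\colon M\to NM$, and let $G=HF$. Since
$E'\otimes NM=0$, we have $E'\otimes G\cong E'\otimes HM$. Thus $H(NM)=N(HM)\cong NG$, and
there is a periodic exact sequence
\begin{equation}
\label{periodic}
G\longrightarrow HM\longrightarrow NG\longrightarrow G.
\end{equation}

Let $O$ be a nonempty clopen set. If $G(O)=0$, then $(NG)(O)=0$ and hence $(HM)(O)=0$,
contrary to \eqref{stalks}. So $G(O)\ne0$. As $O$ contains infinitely many disjoint
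nonempty clopen sets, $G(O)$ is in fact infinite. Let $\mu$ be the least of the cardinals
$|G(O)|$ for nonempty clopen~$O$, and let it be attained at~$O_0$.

Now let $y\in Q$. Since $\iota k_y$ is a summand of $\iota E'\in\cC$, we have
$\cT(\iota k_y,Y)=0$. By \eqref{les}, this means that $\cD(k_y,F)=0$. Partition
$\Omega\setminus\{y\}$ into nonempty clopen subsets $O_1,O_2,\dots$ of~$\Omega$.
The projective resolution
\[
0\longrightarrow\textstyle\bigoplus_{n\ge1}B(O_n)\longrightarrow B\longrightarrow k_y
\longrightarrow0
\]
then shows that $G\to\prod_{n\ge1}G(O_n)$ is bijective. Therefore
\[
G_y\cong\textstyle\prod_{n\ge1}G(O_n)\big/\bigoplus_{n\ge1}G(O_n).
\]
Each $G(O_n)$ contains a vector space of dimension~$\mu$, and the diagonal embeds such a
space into~$G_y$. Hence $|G_y|\ge\mu$ for every $y\in Q$.

Choose $x\in S\cap O_0$. Lemma~\ref{growth} gives $|(NG)_x|\ge2^{\mu}$. By \eqref{stalks}
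and \eqref{periodic}, the kernel of $(NG)_x\to G_x$ has at most two elements, so
$|G_x|\ge2^{\mu}$. But $G_x$ is a quotient of $G(O_0)$, which has cardinality~$\mu$.
This contradiction proves the first assertion.

The kernel of an exact localization is coreflective, which gives the second assertion.
Finally, if $\cJ^{\perp}$ were reflective, then ${}^{\perp}(\cJ^{\perp})$ would be
coreflective by~(R2). This class equals~$\cJ$, since $\cJ={}^{\perp}C(E^*)$.
\end{proof}

By (W4), the category $\cT$ is not well generated. Thus well generation cannot be replaced
by the axioms of \cite{HPS} in Theorem~\ref{cohomological}. The example also shows that
smallness of the generators cannot be omitted from the existence theorem for homological
localizations in \cite[\S\,3.2]{HPS}.

The remaining case is that of a well-generated category with neither ultraproducts nor
length two, if there is one. By Theorem~\ref{formal}, Neeman's problems would be settled
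under Vop\v{e}nka's principle by showing that such a category still has the Vop\v{e}nka
property.

\end{document}
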